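\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\div}{\operatorname{div}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Id}{{\rm Id}}
\newcommand{\n}[1]{\left\|#1\right\|}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\xx}{\mathsf{x}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}
\title[Non-uniqueness with a one-dimensional singular set]
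{Sharp non-uniqueness for the Navier--Stokes equations with a one-dimensional singular set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suitable Leray--Hopf solutions of the three-dimensional Navier--Stokes equations are regular outside a set of parabolic dimension at most one, and they coincide with the classical solution as long as it exists.
We prove that uniqueness fails for finite-energy solutions whose singular set has the same dimension.
For every classical solution, including zero, we construct infinitely many unforced solutions in $C([0,T];L^2(\R^3))$ with the same initial datum.
Each is regular outside a compact set of parabolic box dimension one, has singular times of dimension zero, and belongs to $L^2(0,T;H^s(\R^3))$ for all $s<1$.
Near the singular set the solutions obey the scaling critical bound up to an arbitrarily small power, and under this bound the dimension one is optimal.
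The building block is a planar vortex flow whose lifetime exceeds every power of its Reynolds number.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
This paper concerns the Cauchy problem
\begin{align}\label{eq:NS}
    \begin{cases}
        \partial_t u-\Delta u+\mathbb{P}\div(u\otimes u)=0, \qquad & 0<t<T,\ x\in\R^3,\\
        \div u=0, & 0\leq t\leq T,\ x\in\R^3,\\
        u(0,x)=u_0(x), & x\in\R^3,
    \end{cases}
\end{align}
where $\mathbb{P}$ is the Helmholtz projection.
By a \emph{finite-energy solution} we mean a distributional solution in $C([0,T];L^2(\R^3))$. Such a solution is also mild \cite{FJR}.
We call it \emph{classical} if it lies in $C([0,T];H^m(\R^3))$ for all $m$.

Fujii \cite{Fujii} showed that a fluid at rest can start to move in scaling critical Besov spaces slightly larger than $L^3(\R^3)$.
His flows are sustained by oscillations of unbounded energy.
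It is natural to ask how regular a flow emerging from rest can be, and in particular how small the set through which energy enters the fluid can be.
We show that it suffices to have a set of parabolic dimension one, which is the dimension in the Caffarelli--Kohn--Nirenberg theorem.
The resulting flows miss the Leray--Hopf regularity by less than any positive number of derivatives.

For $\xx=(t,x)$ we put $|\xx|:=|t|^{1/2}+|x|$. Distances and upper box dimensions in space-time refer to this metric.
We say that $u$ is \emph{almost of Type I} with respect to a compact set $\cS\subset[0,T]\times\R^3$ if
\begin{align}\label{typeI}
    |u(\xx)|\leq C_\varepsilon\left(1+\dist(\xx,\cS)^{-1-\varepsilon}\right)
    \qquad\text{for every }\varepsilon>0.
\end{align}
The exponent $-1$ is the one dictated by the scaling $u\mapsto\lambda u(\lambda^2t,\lambda x)$.

\subsection{Known results related to this work}
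Leray \cite{Leray} constructed global solutions in $L^\infty_tL^2_x\cap L^2_t\dot H^1_x$ satisfying the energy inequality, and proved that they agree with the classical solution while it exists.
Caffarelli--Kohn--Nirenberg \cite{CKN} proved that the singular set of a suitable weak solution has zero one-dimensional parabolic Hausdorff measure.
Scheffer \cite{Scheffer} showed that this dimension is optimal for the Navier--Stokes inequality.

Lions \cite{Lions} proved the energy equality for Leray--Hopf solutions in $L^4_tL^4_x$, and Shinbrot \cite{Shinbrot} extended it to $L^p_tL^q_x$ with $2/p+2/q\leq1$ and $q\geq4$.
Galdi \cite{Galdi} proved that every distributional solution in $L^4_tL^4_x$ with $L^2$ datum is a Leray--Hopf solution.
The Onsager condition $u\in L^3_tB^s_{3,\infty}$ with $s>1/3$ also gives the energy equality \cite{CCFS}.
Cheskidov--Luo \cite{CL20} gave heuristics, based on intermittency of dimension one, suggesting that such conditions are sharp.
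In terms of the singular set, we have the following.

\begin{prop}\label{prop:uniq}
Let $\bar u$ be a classical solution and $u$ a finite-energy solution of \eqref{eq:NS} with the same datum.
Then $u=\bar u$ under either of the following assumptions.
\begin{itemize}
\item[\rm(U1)] The bound \eqref{typeI} holds for a compact set $\cS$ of dimension less than one.
\item[\rm(U2)] $u\in L^\infty_{\rm loc}([0,T]\setminus E;L^\infty(\R^3))$ for a countable closed set $E$.
\end{itemize}
\end{prop}
Indeed, (U1) gives $u\in L^4_tL^4_x$, so \cite{Galdi} and weak-strong uniqueness apply.
Under (U2), $u$ is smooth on each component of $(0,T)\setminus E$, and $e^{-Ct}\n{u-\bar u}_{L^2}^2$ is non-increasing there, with $C=2\n{\nabla\bar u}_{L^\infty}$.
This function is continuous and $E$ is countable, so it is non-increasing on $[0,T]$.

We turn to non-uniqueness.
Buckmaster--Vicol \cite{BV} constructed non-unique solutions in $C_tH^\beta$ with a small $\beta>0$.
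Buckmaster--Colombo--Vicol \cite{BCV} obtained finite-energy solutions whose singular times have dimension less than one.
Cheskidov--Luo \cite{CL22} made this dimension arbitrarily small for solutions in $L^p_tL^\infty_x$ with $p<2$, without a bound on the energy.
These theorems do not localize the singularities in space.
Coiculescu--Palasek \cite{CP} and Cheskidov--Dai--Palasek \cite{CDP} used viscous inverse cascades to construct solutions with one singular time and unbounded energy.
Singular steady flows were constructed in \cite{Fujii,CH}, and steady flows of finite energy by Zhao \cite{Zhao}.
Nguyen--Wang \cite{NW} reached $C_tW^{1,q}$ with $q$ slightly above $6/5$, using the moving vortices of \cite{BCK}.
Non-uniqueness of Leray--Hopf solutions is the subject of \cite{HWY,HQSZ}. It requires rough initial data, or a prior breakdown of the classical solution.

\subsection{Main results}
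\begin{thm}\label{thm:main}
Let $\bar u$ be a classical solution of \eqref{eq:NS} on $[0,T]$, for instance $\bar u=0$.
Then there are infinitely many finite-energy solutions $u$ with $u(0)=\bar u(0)$, each of which has the following properties.
\begin{itemize}
\item[\rm(i)] There is a compact set $\cS\subset(0,T)\times\R^3$ of parabolic box dimension one such that \eqref{typeI} holds.
Outside $\cS$, the solution is continuous, and smooth in $x$.
\item[\rm(ii)] The projection of $\cS$ onto the time axis has box dimension zero.
\item[\rm(iii)] $u\in L^p(0,T;B^s_{q,\infty}(\R^3))$ for all $1\leq p\leq\infty$, $2\leq q\leq\infty$ and
\begin{align*}
    0<s<\min\left\{1,\ \frac2p+\frac2q-1\right\}.
\end{align*}
\end{itemize}
In particular,
\begin{align*}
    u\in C([0,T];L^2(\R^3))\cap\bigcap_{s<1}L^2(0,T;H^s(\R^3)).
\end{align*}
\end{thm}

\begin{rem}
We add some comments on the theorem.
\begin{enumerate}[label=\arabic*.]
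\item By Proposition \ref{prop:uniq}, the dimension in (i) cannot be lowered, and the set in (ii) cannot be countable.
\item One and the same solution belongs to $L^3_tB^s_{3,\infty}$ for all $s<1/3$, and to $L^p_tL^q_x$ for all $q\geq2$ with $2/p+2/q>1$.
For $\bar u=0$ it creates energy.
Hence the Onsager exponent and the Lions--Shinbrot line are sharp among finite-energy solutions, even under (i) and (ii).
\item Leray's solution with datum $u_0\in L^2$ is classical on some time interval.
We may apply the theorem there and then restart Leray's construction.
Thus every solenoidal $u_0\in L^2$ has infinitely many solutions in $L^\infty(0,T;L^2)\cap\bigcap_{s<1}L^2(0,T;H^s)$.
\item We do not reach $L^2_tH^1_x$, and our solutions are neither Leray--Hopf nor suitable.
In our scheme the dissipation grows from one generation of building blocks to the next, so the endpoint would require a further idea.
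\end{enumerate}
\end{rem}

\subsection{Outline of the proof}
As in \cite{CP,CDP,Fujii}, the self-interaction of a fine flow drives a coarser one.
Our fine flows are thin vortex tubes, which play the role of the Mikado flows of \cite{DS}.
Consider a planar flow $v$ placed across a tube of length one.
Its pressure deficit acts as a tension along the tube, with total strength proportional to $\iint|v|^2\,dy\,dt$.
Viscosity removes the tube at no cost, but a force is needed to create it.
We supply this force by smaller tubes, and so on.
If the planar Reynolds number is a power of a parameter $N$, each step multiplies the total length of the tubes by a power of $N$.
To obtain a limit set of dimension one, the tubes must therefore be created at a width smaller than their final width by \emph{every} power of $N$.

We achieve this by a planar inverse cascade.
Four concentric regular $N$-gons of vortices, with signs $+,-,-,+$, have zero total circulation.
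Their interaction energy is of order $N^2$, whereas doubling their size costs an energy of order $N$.
So the conservation laws allow an expansion by a factor $e^{cN}$.
It is carried out by $N$ small vortex dipoles, which shuttle between the polygons and transport angular impulse.
The dipoles are reflected by the three-vortex exchange scattering described by Aref \cite{Aref}.
The use of a messenger is borrowed from celestial mechanics \cite{Xia}, and steering by tiny forces near an unstable orbit from the control of chaos \cite{OGY}.
The viscous cores are described by the expansion of Gallay \cite{Gallay}; see also \cite{DG,DD}.

Finally, we arrange the tubes in a tree of space-time cells, which recalls Scheffer's Cantor construction \cite{Scheffer}, and write $u=\bar u+\sum_QU_Q+e$.
The tubes are very unstable, so $e$ cannot be found by perturbation alone.
Instead, each tube is covered by smaller cells whose tubes cancel its interaction with $e$ on average.
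Their strengths and the remainder $e$ are determined together by one fixed point argument.

\subsection{Organization of this paper}
Section \ref{sec:pre} collects notation and standard estimates.
Section \ref{sec:planar} constructs the planar flow, and Section \ref{sec:block} turns it into a three-dimensional building block.
Theorem \ref{thm:main} is proved in Section \ref{sec:pf}.

\section{Preliminaries}\label{sec:pre}
The letters $C$ and $c$ denote positive constants, and $A\sim B$ means $cB\leq A\leq CB$.
We write $\jap{y}:=(1+|y|^2)^{1/2}$ and $u\odot v:=u\otimes v+v\otimes u$. The traceless part of a matrix $A$ is denoted by $A^\circ$.
The kernel $\mathsf{O}$ of $e^{t\Delta}\mathbb{P}$ on $\R^3$ is divergence-free and satisfies
\begin{align}\label{oseen}
    |\partial_t^j\nabla^\alpha\mathsf{O}(\xx)|\leq C|\xx|^{-3-2j-|\alpha|}\qquad(t>0).
\end{align}
We use the following form of Serrin's interior regularity theorem; see \cite{Serrin} and \cite[Appendix]{CSTY}.
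If a distributional solution is bounded by $r^{-1}$ on a backward parabolic cylinder of radius $r$, then
\begin{align}\label{serrin}
    |\nabla^ku|\leq C_kr^{-1-k}\qquad\text{on the cylinder of radius }r/2.
\end{align}

The rest of this section concerns $\R^2$. Put
\begin{align*}
    K(\xi):=\frac{\xi^\perp}{|\xi|^2},\qquad
    G(\xi):=\frac{1}{4\pi}e^{-|\xi|^2/4},\qquad
    \cL:=\Delta+\frac12\xi\cdot\nabla+1.
\end{align*}
The vorticity equation with force $g$ is
\begin{align}\label{eq:vort}
    \partial_t\omega+v\cdot\nabla\omega-\Delta\omega=g,\qquad v=\frac1{2\pi}K*\omega.
\end{align}

\begin{lemm}\label{lemm:drift}
Let $v$ be smooth, bounded and solenoidal, and let $\Gamma(t,y;t',y')$ be the fundamental solution of $\partial_t+v\cdot\nabla-\Delta$.
Then $0\leq\Gamma\leq C/(t-t')$ with an absolute constant $C$.
If $|v|\leq Bt^{-1/2}$ with $B\geq1$, then for $k\geq3$ and $0<t'<t$,
\begin{align*}
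    \int_{\R^2}\Gamma(t,y;t',y')\jap{y'/\sqrt{t'}}^{-k}dy'
    \leq C_kB^{k+2}\frac{t'}{t}\jap{y/\sqrt t}^{-k}.
\end{align*}
\end{lemm}
\begin{proof}
The first bound is Nash's estimate; see \cite{CarlenLoss}.
By the maximum principle, the integral of $\Gamma e^{\alpha\cdot(y-y')}$ in either $y$ or $y'$ is at most $\exp(|\alpha|^2(t-t')+2B|\alpha|\sqrt{t-t'})$.
We take $|\alpha|=(B\sqrt{t-t'})^{-1}$ and use the semigroup property at the midpoint of $[t',t]$. This gives
\begin{align*}
    \Gamma\leq\frac{C}{t-t'}\exp\left(-\frac{|y-y'|}{CB\sqrt{t-t'}}\right).
\end{align*}
Integrating this bound, separately for $t'\leq t/2$ and $t'>t/2$, proves the lemma.
\end{proof}

For a vorticity $\omega$ we set
\begin{align*}
    \mathsf{W}(t):=\n{\jap{\xi}^6\,t\,\omega(t,\sqrt t\,\xi)}_{L^2_\xi}.
\end{align*}
\begin{lemm}[\cite{GW02,GW05}]\label{lemm:GW}
There is $\varepsilon_1\in(0,1)$ with the following property.
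Let $\omega$ solve \eqref{eq:vort} with $g=0$ for $t\geq t_0>0$. Assume that $\mathsf{W}(t_0)<\infty$ and that the moments of $\omega(t)$ of order at most three vanish for all $t$.
Then $\mathsf{W}(t)\to0$ as $t\to\infty$.
If $\mathsf{W}(t_0)\leq\varepsilon_1$, then $\mathsf{W}(t)\leq C(t_0/t)^{3/2}$.
\end{lemm}
\begin{proof}
The first claim is the global convergence theorem of \cite{GW05} for zero circulation.
By \cite{GW02}, the time-$\tau$ map in the variables $(\log t,\xi)$ equals $e^{\tau\cL}$ up to a quadratic error in this norm.
Moreover, $\n{e^{\tau\cL}}\leq Ce^{-2\tau}$ on functions with the stated moments.
We fix $\tau$ large, take $\varepsilon_1$ small, and iterate.
\end{proof}

Let $\cZ_m$ be the Fr\'echet space of functions $w$ such that $\jap{\xi}^{-m}\nabla^\alpha(w/G)$ is bounded for every $\alpha$, and let $\cZ:=\bigcup_m\cZ_m$.
A subset of $\cZ$ is called bounded if it is bounded in some $\cZ_m$.
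By Mehler's formula, $e^{\tau\cL}$ is bounded on $\cZ_m$ uniformly in $\tau\geq0$.
The next lemma is essentially contained in \cite{Gallay}.

\begin{lemm}\label{lemm:Lambda}
Let $\Lambda w:=(K*G)\cdot\nabla w+(K*w)\cdot\nabla G$.
On the subspace of $\cZ$ of functions with zero angular average and zero first moments, $\Lambda$ has a linear inverse which maps bounded sets to bounded sets.
\end{lemm}
\begin{proof}
Let $\vartheta$ be the polar angle, $\Delta\psi=w$, and $\Omega:=(1-e^{-|\xi|^2/4})/|\xi|^2$.
Then $\Lambda w=\partial_\vartheta(\Omega w+\pi G\psi)$.
So $\Lambda w=f$ is equivalent to
\begin{align*}
    (\Delta+h)\psi=F,\qquad h:=\pi G/\Omega,\qquad F:=\Omega^{-1}\partial_\vartheta^{-1}f.
\end{align*}
On $\dot H^1$ functions of zero angular average, $\Delta+h$ is a compact perturbation of $\Delta$.
It annihilates $\Omega\xi_1$ and $\Omega\xi_2$.
Their radial part is positive, so the ground state transform shows that they span the kernel.
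The function $F$ is orthogonal to both, because the first moments of $f$ vanish.
Hence a solution $\psi$ exists, and all its derivatives are bounded by elliptic regularity.
Then $w=F-h\psi\in\cZ$.
We remove the first moments of $w$ by subtracting multiples of $\partial_1G,\partial_2G\in\ker\Lambda$.
\end{proof}

\section{Long-lived planar flows}\label{sec:planar}
In this section, $a\geq200$ is a fixed integer and $N$ is a large integer.
A planar field or a configuration of points is called \emph{$N$-fold symmetric} if it is invariant under rotation by $2\pi/N$.
We write $F=O_*(h(t))$ if for every $k$ there is an exponent $C_k$, \emph{independent of $a$}, such that
\begin{align*}
    |(t\partial_t)^j(\sqrt t\,\nabla)^\alpha F(t,y)|\leq N^{C_k}h(t)\jap{y/\sqrt t}^{-k}
    \qquad(j+|\alpha|\leq k)
\end{align*}
for all $N\geq N_0(k,a)$.
Exponents in expressions $N^{C}$ are likewise independent of $a$.

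\begin{thm}\label{thm:planar}
For large $N$, there are smooth $N$-fold symmetric fields $v,p,\mathfrak{f},\Theta$ on $[e^{-N/100},\infty)\times\R^2$, with $\Theta$ a symmetric matrix, such that
\begin{align*}
    \partial_tv-\Delta v+\div(v\otimes v)+\nabla p=\mathfrak{f},\qquad\div v=0,\qquad v=\div\Theta.
\end{align*}
They satisfy
\begin{align*}
    \Theta,\ \sqrt t\,v,\ tp=O_*(\jap{t}^{-5/4}),\qquad
    \mathfrak{f}=O_*(N^{-a}t^{-3/2}),\qquad
    \int_{1/2}^1\n{v(t)}_{L^2}^2dt\geq N^{-C}.
\end{align*}
\end{thm}

\subsection{Reduction to point vortices}
We use $N$-fold symmetric configurations $z=(z_i)$ of $6N$ points.
Three of the six orbits have sign $\sigma_i=1$ and three have $\sigma_i=-1$.
Tuples are measured by the maximum over $i$.
The circulations are $2\pi J\sigma_i$ with $J:=N^{200}$. We put $\theta:=Jt$, and a dot denotes $d/d\theta$.
A continuous path $z$ on $[1,\theta_1]$, where $\theta_1\leq e^N$, is called \emph{admissible} if
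\begin{align*}
    |z_i|\leq N\sqrt\theta,\qquad|z_i-z_j|\geq N^{-10}\sqrt\theta\quad(i\neq j).
\end{align*}

\begin{lemm}\label{lemm:core}
There is a symmetry preserving map $\mathcal{C}$ on admissible paths with
\begin{align}\label{est:C}
\begin{aligned}
    \sqrt\theta\,|\mathcal{C}[z](\theta)|&\leq N^{-150},\\
    \sqrt\theta\,|\mathcal{C}[z](\theta)-\mathcal{C}[z'](\theta)|&\leq N^{-150}\sup_{\theta'\leq\theta}\frac{|z(\theta')-z'(\theta')|}{\sqrt{\theta'}},
\end{aligned}
\end{align}
which has the following property.
Suppose that an admissible path solves
\begin{align}\label{eq:PV}
    \dot z_i=\sum_{j\neq i}\sigma_jK(z_i-z_j)+\mathcal{C}_i[z]+\mathsf{u}_i
\end{align}
with a symmetric control $\mathsf{u}$ such that $|(\theta\partial_\theta)^k(\sqrt\theta\,\mathsf{u})|\leq N^{C_k-a}$ for each $k$ and large $N$.
Then there are $N$-fold symmetric $\omega=O_*(t^{-1})$ and $g=O_*(N^{-a}t^{-2})$ of zero mean which solve \eqref{eq:vort} for $1\leq Jt\leq\theta_1$.
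At each time, $t|\omega|\geq2$ on a disc of radius $\sqrt t$.
\end{lemm}

\begin{proof}
\noindent{\it Step 1. The equations for the profiles.}
Put $\tau:=\log\theta\in[0,N]$ and $Z:=z/\sqrt\theta$. We look for
\begin{align*}
    \omega=\frac{2\pi J}{t}\sum_i\sigma_iw_i\Bigl(\tau,\frac{y-z_i}{\sqrt t}\Bigr),
    \qquad\int w_i\,d\xi=1,\quad\int\xi w_i\,d\xi=0.
\end{align*}
We replace the velocity induced by the other vortices by the solenoidal polynomial
\begin{align*}
    E_i(\xi):=\sum_{j\neq i}\sigma_j\sum_{|\alpha|\leq a}\frac{\partial^\alpha K(Z_i-Z_j)}{\alpha!}
    \int\Bigl(\frac{\xi-\xi'}{\sqrt J}\Bigr)^\alpha w_j(\xi')\,d\xi'.
\end{align*}
Let $V_i:=\int E_iw_i\,d\xi$.
If $\dot z=V/\sqrt\theta$, then the residual of the $i$-th vortex is
\begin{align*}
    \mathcal{R}_i:=\partial_\tau w_i-\cL w_i+J\sigma_i(K*w_i)\cdot\nabla w_i+\sqrt J(E_i-V_i)\cdot\nabla w_i,
\end{align*}
up to a Taylor remainder.
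When the $w_i$ are bounded in $\cZ$, that remainder is $O(N^{C-90a})$ in $\cZ$ and has zero mass.
The mass and the first moments of $\mathcal{R}_i$ vanish.

We let the profiles be functions of $Z$ and of finitely many variables $m_1,\dots,m_n\in\cZ^{6N}$.
Consider functions $F(Z,m)$ which are polynomial in $m$ and smooth in $Z$ on $\{|Z_i|<2N,\ |Z_i-Z_j|>N^{-10}/2\}$.
We write $F\in\cO(\delta)$ if each derivative $\delta^{-1}(N^{-10}D_Z)^\alpha D_m^\beta F$ maps bounded sets to bounded sets, uniformly in $Z$ and $N$.
For profiles in $\cO(1)$ we have
\begin{align}\label{est:EV}
    V,\ \ N^{-10}\sqrt J(E-V)\in\cO(N^{11}),\qquad
    V_i-\sum_{j\neq i}\sigma_jK(Z_i-Z_j)\in\cO(N^{-169}).
\end{align}
The variables obey a triangular system
\begin{align}\label{eq:memory}
    \partial_\tau Z=V-\frac Z2,\qquad
    \partial_\tau m_k=\cL m_k+N^{-1}F_k(Z,m_1,\dots,m_{k-1}),\qquad m_k(0)=0,
\end{align}
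where $F_k\in\cO(1)$ is radial with zero mass.
Since $\tau\leq N$, the $m_k$ stay bounded, and they depend on the past of $Z$ with Lipschitz constant $CN^{10}$.
We read $\partial_\tau$ in $\mathcal{R}$ as the derivative along \eqref{eq:memory}.
It maps $\cO(\delta)$ to $\cO(N^{21}\delta)$, and $\mathcal{R}$ is again a function of $(Z,m)$.

\smallskip
\noindent{\it Step 2. Improvement of the residual.}
For $w=G$, the residual lies in $\cO(N^{21})$ and has zero angular average.
Adding $-(J\sigma_i)^{-1}\Lambda^{-1}\mathcal{R}_i$ to $w_i$, we arrive at
\begin{align}\label{ind}
    w-G\in\cO(N^{-150}),\qquad\mathcal{R}\in\cO(\delta),\qquad\delta\leq N^{-158}.
\end{align}
Assume \eqref{ind}, and let $\bar{\mathcal{R}}$ be the angular average of $\mathcal{R}$.
We introduce $m_{n+1}$ with $F_{n+1}:=-\bar{\mathcal{R}}/\delta$, and add the radial function $\bar w:=N\delta m_{n+1}$ to $w$.
This cancels $\bar{\mathcal{R}}$.
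Radial functions do not interact with each other, so the new terms are of two kinds.
\begin{itemize}
\item The terms
\begin{align*}
    J\sigma_i\bigl((K*\bar w_i)\cdot\nabla(w_i-G)+(K*(w_i-G))\cdot\nabla\bar w_i\bigr)+\sqrt J(E_i-V_i)\cdot\nabla\bar w_i
\end{align*}
lie in $\cO(N^{51}\delta)$ and have zero angular average.
\item The fields $E$ and $V$ change by $\cO(N^{-168}\delta)$, because $\bar w$ has zero mass and zero first moments. The resulting terms lie in $\cO(N^{-68}\delta)$.
\end{itemize}
We now remove the non-radial part of the residual by Lemma \ref{lemm:Lambda}.
The corrector lies in $\cO(N^{-149}\delta)$, and the terms it creates lie in $\cO(N^{-99}\delta)$.
Thus \eqref{ind} holds with $N^{-68}\delta$ in place of $\delta$.
After finitely many steps, $\delta\leq N^{-a}$. All the steps preserve the symmetry.

Finally, we define
\begin{align*}
    \mathcal{C}_i[z]:=\theta^{-1/2}\Bigl(V_i-\sum_{j\neq i}\sigma_jK(Z_i-Z_j)\Bigr),
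\end{align*}
where $m$ is computed from the path by \eqref{eq:memory}.
Then \eqref{est:C} follows from \eqref{est:EV}.
The control adds a term of zero mass and size $N^{C-a}$ to the residual.
Each derivative $t\partial_t$ costs a fixed power of $N$, and $|z_i|\leq N^{101}\sqrt t$.
This gives the bounds on $\omega$ and $g$.
The last claim follows from $w-G\in\cO(N^{-150})$.
\end{proof}

\subsection{An expanding configuration}
\begin{lemm}\label{lemm:machine}
For large $N$, system \eqref{eq:PV} has an admissible solution on $[1,ce^{N/20}]$ with a control as in Lemma \ref{lemm:core}.
\end{lemm}

\begin{proof}
By \eqref{est:C}, system \eqref{eq:PV} has unique solutions which depend continuously on parameters, as long as they are admissible.
We fix a small absolute constant $\varepsilon_0$, then a large absolute constant $B$, and then let $N\to\infty$.
Put $D:=N^{-9}$.

\smallskip
\noindent{\it Step 1. Triples and rings.}
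Let $z_0,z_1$ have sign $\sigma$ and let $z_2$ have sign $-\sigma$.
Let $\mathcal{A}$ be the signed area of the triangle $z_0z_1z_2$, and put
\begin{gather*}
    l_j:=|z_j-z_2|,\qquad d:=\frac{l_0l_1}{|z_0-z_1|},\qquad\zeta:=z_0+z_1-z_2,\\
    X:=\frac{l_0^2}{d^2}-1,\qquad Y:=\frac{l_1^2}{d^2}-1,\qquad\mu:=\frac{4\sigma\mathcal{A}}{l_0^2l_1^2}.
\end{gather*}
For an isolated triple, differentiation of the side lengths gives
\begin{align}\label{eq:triple}
    \dot d=0,\qquad\dot\zeta=0,\qquad\dot X=-\mu X,\qquad\dot Y=\mu Y.
\end{align}
We also have the identities
\begin{align}\label{id:triple}
\begin{aligned}
    1-XY&=2d^{-2}(z_0-z_2)\cdot(z_1-z_2),\\
    16d^{-4}\mathcal{A}^2&=4(1+X)(1+Y)-(1-XY)^2.
\end{aligned}
\end{align}
The \emph{box} is the set $\{|X|,|Y|\leq\varepsilon_0,\ \mu>0\}$ of nearly equilateral triples.
There $d^2\mu=\sqrt3+O(\varepsilon_0)$, and the argument $\varphi$ of $z_0-z_2$ satisfies $d^2\dot\varphi=\sigma+O(\varepsilon_0)$.
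We use $(X,Y,\log d,\varphi,\zeta)$ as coordinates in the box.

Four of the orbits are \emph{rings}, with signs $(\sigma_1,\dots,\sigma_4)=(+,-,-,+)$ and radii $r_1<\dots<r_4$.
The other two orbits form $N$ \emph{messengers}.
When a messenger and a ring vortex form a triple in the box, we regard $\zeta$ as the position of the ring vortex.
Put
\begin{align*}
    S_k:=\sum_{\nu\leq k}\sigma_\nu r_\nu^2,\qquad
    \mathsf{g}(q):=\log\frac{(2+q)(4+q)}{(1+q)(3+q)}.
\end{align*}
The function $\mathsf{g}$ is decreasing, and $\mathsf{g}(0)-\mathsf{g}(1)>0.35$.
So for $1\leq\ell\leq e^{N/40}$ we may define $q=q(\ell)\in[0,1]$ by
\begin{align}\label{def:q}
    \frac N4\mathsf{g}(q)+3\log\ell=\frac N4\mathsf{g}(0).
\end{align}
Let $S_k^*(\ell)$ be the value of $S_k$ for the reference radii $r_\nu^2=\ell^2(\nu+q)$. Note that $S_4^*=0$.

We say that a solution is \emph{trapped at ring $\nu$ with scale $\ell$} at a time $\theta\sim\ell^2$ if the following conditions hold.
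\begin{itemize}
\item Each messenger forms a triple in the box with a vortex of ring $\nu$, and $D\ell/2\leq d\leq2D\ell$.
\item $|S_k-S_k^*(\ell)|\leq CD\ell^2$ for $1\leq k\leq4$.
\item If no further control is applied, the triple stays in the box during $[\theta,\theta+Nd^2]$.
\end{itemize}
Near such a time we use \emph{local units}, in which the initial value of $d$ is one and the initial time is zero.
In these units, the vortices outside the triple are at distance at least $cN^8$ from it and from each other.
Hence \eqref{eq:triple} holds, and the other vortices are at rest, up to terms of size at most $N^{-6}$.
The Lipschitz constant of these terms with respect to the past of the path is also at most $N^{-6}$.
This remains true while the sides of the triple are comparable to $d$.

In particular, solutions enter the box through $|X|=\varepsilon_0$ and leave it transversally through $|Y|=\varepsilon_0$.
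Consider a connected family of solutions in which both exit faces occur.
Exit through a given face before a given time is an open condition, so some member stays in the box for the time $Nd^2$.
Applying this with $X=0$, $d=D$ and the reference radii, we obtain a solution trapped at ring $1$ with scale $1$ at $\theta=1$.

\smallskip
\noindent{\it Step 2. Release of the messenger.}
Suppose that the solution is trapped, and use local units.
We apply the control $s\chi(\theta)\partial_Y$, where $0\leq s\leq N^{-a}$ and $\chi\in C_c^\infty((0,1))$ is non-negative with integral one.
We compare the solutions with parameters $s$ and $0$.
Let $P$ be the difference of their values of $Y$.
Let $Q$ be the sum of the moduli of the differences in $X$, in $\log d$, in $\sqrt{\varepsilon_0}\,\varphi$, and in the tuple of remaining positions.
Let $H$ be the running maximum of $|P|+Q$.
While both solutions are in the box,
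\begin{align*}
    |\dot P-\sqrt3P-s\chi|\leq C\sqrt{\varepsilon_0}\,H,\qquad\dot Q\leq C\sqrt{\varepsilon_0}\,H.
\end{align*}
Gronwall's inequality gives $H(1)\leq Cs$. It follows that $P(1)\geq s/2$ and $H(1)\leq2P(1)$.
Afterwards, as long as $H\leq3P$, we have $\dot P\geq P\geq\dot Q$, and so $H\leq2P$ persists.
Thus for $s=N^{-a}$ the triple leaves through $Y=\varepsilon_0$ before time $C+a\log N$.

For $s=0$ it does not leave before time $N$.
Hence there is an interval of parameters $s$ for which it leaves through $Y=\varepsilon_0$, with an exit time that varies continuously from at most $N/4$ to at least $3N/4$.
Over this interval, the exit value of $\varphi$ varies by at least $N/4$.

After the exit, $|XY|\leq2\varepsilon_0^2$. By \eqref{eq:triple} and \eqref{id:triple}, $Y$ reaches $B^2$ in a bounded time.
At that moment $(z_0,z_2)$ is a dipole of width $d(1+O(B^{-2}))$, at distance about $Bd$ from $z_1$.
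It moves in the direction of $z_2-z_1$, up to an angle $O(1/B)$.
We call this dipole the messenger and assign $z_1$ to ring $\nu$.
As $s$ varies, the direction of motion takes every value.

\smallskip
\noindent{\it Step 3. Flight and capture.}
Choose an adjacent ring $\nu'$ and a sign $\pm$.
Let $\alpha$ be the angle between the direction of motion and the radial direction towards ring $\nu'$.
We restrict $s$ to an interval on which $\pm\alpha$ stays in $[1/10,1/5]$ and runs from one end to the other.
Since $r_\nu/r_{\nu'}\leq3/2$, the corresponding rays cross the circle of ring $\nu'$ at an angle at most $1/3$ to the radius.
We follow the solution until $z_2$ is at distance $Bd$ from that circle.

Let $\lambda\geq Bd/2$ be the distance from $z_2$ to the two circles.
The dipole has speed about $1/d$.
At its position, the other vortices induce a velocity $O(\lambda^{-1}+N^2/\ell)$ with gradient $O(\lambda^{-2}+N^3/\ell^2)$.
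A continuity argument shows that the flight lasts for a time comparable to $d\ell$, and that the width and the direction of the dipole change by relative amounts $O(1/B)$.
Meanwhile the ring vortices move by $O(N^2d)=o(\ell)$.

A ring induces no radial velocity on itself, and its radial effect on another ring is exponentially small in $N$.
The messengers induce the velocity $O(d\lambda^{-2}+N^3d/\ell^2)$ on rings $\nu$ and $\nu'$, and $O(Nd/\ell^2)$ on the other two.
Hence $r_\nu$ changes by $O(d/B)$ during the flight, and the radii of the other two rings change by $o(d)$.
At the release, however, the position of the vortex of ring $\nu$ was changed from $\zeta$ to $z_1=\zeta-(z_0-z_2)$.
In total, $r_\nu^2$ changes by
\begin{align}\label{transfer}
    2\iota\,r_\nu d\sin\alpha+O(d\ell/B),
\end{align}
where the sign $\iota$ does not depend on $\alpha$.

As $s$ varies, the arrival point sweeps an arc of angle at least $c$ relative to ring $\nu'$.
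We pick a vortex in the middle of this arc and label the new triple so that it is $z_0$.
There is a subinterval on which its tangential offset from the messenger stays in $[-Bd,Bd]$ and runs from one end to the other.
By \eqref{id:triple}, $XY$ then takes large values of both signs.
We restrict $s$ once more, so that $XY$ runs through $[-\varepsilon_0^2/2,\varepsilon_0^2/2]$.
Here $X\sim B^2$, and $\mu>0$ because the dipole approaches $z_0$.
By \eqref{eq:triple}, the triple enters the box in a bounded local time.
For the end members of the family, $Y=\pm\varepsilon_0/2+o(1)$ on entry, so they leave through opposite faces.
By Step 1, some member stays in the box for the time $Nd^2$. We fix this value of $s$.

\smallskip
\noindent{\it Step 4. Iteration.}
We visit the rings in the order $1,2,3,4,3,2,1,\dots$, with the scales $\ell_n:=(1+c_1D)^n$.
It remains to propagate the first two trapping conditions.
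The point vortex system conserves
\begin{align*}
    \mathcal{I}:=\frac1N\sum_i\sigma_i|z_i|^2,\qquad
    \mathcal{H}:=-\frac1N\sum_{i<j}\sigma_i\sigma_j\log|z_i-z_j|.
\end{align*}
For \eqref{eq:PV}, we have $|\dot{\mathcal{I}}|+\theta|\dot{\mathcal{H}}|\leq N^{-130}$.
Hence $\mathcal{H}$ changes by $o(1)$ in total, and $S_4=\mathcal{I}+O(d^2)=o(D\ell_n^2)$ at each capture.

Let $k\in\{1,2,3\}$.
A flight which does not cross the gap between rings $k$ and $k+1$ changes $S_k$ by $o(D\ell_n^2)$.
By \eqref{transfer}, a flight across this gap changes $S_k$ by an amount comparable to $D\ell_n^2$, whose sign we may choose.
Each gap is crossed at least once in five consecutive flights, and $S_k^*(\ell_n)$ changes by $O(c_1D\ell_n^2)$ per flight.
We fix $c_1$ small and always choose the sign that moves $S_k$ towards $S_k^*$.
Then $|S_k-S_k^*(\ell_n)|\leq CD\ell_n^2$ for all $n$.

We now evaluate $\mathcal{H}$ at a capture.
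The triple contributes $\log d$. Its interaction with the rest is that of a single vortex at $\zeta$, up to $O(N^2D)$.
The product formula for roots of unity and \eqref{def:q} give
\begin{align*}
    \mathcal{H}+2\log N
    &=\frac N2\log\frac{r_2r_4}{r_1r_3}+\frac12\sum_\nu\log r_\nu+\log d+o(1)\\
    &=\frac N4\mathsf{g}(0)+\log\frac{d}{\ell_n}+\frac14\sum_\nu\log(\nu+q)+o(1).
\end{align*}
Since $24\leq\prod_\nu(\nu+q)\leq120$, we conclude that $0.6\leq d/(D\ell_n)\leq1.1$.
Finally, the $n$-th step takes a time comparable to $D\ell_n^2$, so $\theta\sim\ell_n^2$.
Thus the solution is trapped again and remains admissible.
We continue until $\ell_n$ reaches $e^{N/40}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:planar}}
Let $\omega$ and $g$ be given by Lemmas \ref{lemm:core} and \ref{lemm:machine}.
The moment $I(t):=\int|y|^2\omega\,dy$ satisfies $I'=\int|y|^2g\,dy$.
So $I=O(N^{C-a}t)$ for $t\geq N^a$.
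We subtract $\frac14I(t)t^{-2}(\Delta G)(y/\sqrt t)$ from $\omega$.
This keeps the bounds of Lemma \ref{lemm:core} and makes $\int|y|^2\omega=\int|y|^2g=0$.

Put $T_*:=e^{N/25}$.
We cut off $g$ smoothly between $T_*$ and $2T_*$, and continue $\omega$ after $T_*$ as the global solution of \eqref{eq:vort} with this force.
Then $\n{\omega}_{L^1}\leq N^C$.
The first part of Lemma \ref{lemm:drift} gives $|\omega|\leq N^C/t$, and hence $|v|\leq N^C/\sqrt t$.
The second part gives $|\omega|\leq N^{C_k}t^{-1}\jap{y/\sqrt t}^{-k}$ for every $k$.
Parabolic smoothing on time intervals of length $t/N^C$, followed by interpolation, yields $\omega=O_*(t^{-1})$ for $t\geq2N^a$.

By symmetry and the two moment conditions, $\omega$ and $g$ are orthogonal to all biharmonic polynomials of degree less than $N$.
These include all polynomials of degree at most three.
Since $\mathsf{W}(T_*)\geq1$, Lemma \ref{lemm:GW} shows that there is a last time $T\geq T_*$ with $\mathsf{W}(T)=\varepsilon_1$.
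It also shows that $\mathsf{W}(t)\leq C(T/t)^{3/2}$ for $t\geq2T$.
We rescale so that $T=1$. The flow is then defined for $t\geq e^{-N/100}$, and $g=0$ for $t\geq2$.
Interpolating with the previous bounds, we obtain $t\omega=O_*(\jap{t}^{-5/4})$.

Let $\Delta^{-2}$ denote convolution with $(8\pi)^{-1}|y|^2\log|y|$.
The Taylor coefficients of this kernel are biharmonic, so the moment conditions give
\begin{align*}
    \Delta^{-2}\omega=O_*(t\jap{t}^{-5/4}),\qquad\Delta^{-2}g=O_*(N^{-a}).
\end{align*}
We put $\Theta:=\nabla h+(\nabla h)^\top$ with $h:=\nabla^\perp\Delta^{-2}\omega$, and $\mathfrak{f}:=\nabla^\perp\Delta^{-1}g$.
Then $\div\Theta=v$.
The bound on $p$ follows by integrating $\nabla p$ from spatial infinity.
Lastly, interpolation gives $\varepsilon_1=\mathsf{W}(1)\leq N^C\n{v(1)}_{L^2}^{1/4}$.
Since $\n{\partial_tv}_{L^2}\leq N^C$ on $[1/2,1]$, the lower bound follows.
\qed

\section{Principal part of solutions and perturbed forces}\label{sec:block}
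For $0<\gamma\leq1/100$ and small $\eta>0$, we put
\begin{align*}
    \kappa:=\eta^\gamma,\qquad R:=\kappa^{-1/10},\qquad M:=\kappa^{-1/100}.
\end{align*}
Let $\rho$ be the largest power of $2$ with $\rho^{4\gamma}\leq\eta\kappa$, and let $\tau_*$ be the largest power of $4$ with $\tau_*\leq\eta/\kappa$.
Note that $\rho\leq\eta^{25}$.
A \emph{level} is a power $\tau$ of $4$ with $\rho^2\leq\tau\leq\tau_*$.

The \emph{model cell} is $\mathcal{Q}:=[0,16)\times[-2,2)^3$. It comes with a \emph{phase} $h\in[0,1)$.
Let $\mathbf{e}_1,\dots,\mathbf{e}_6$ be unit vectors along the axes of an icosahedron.
The matrices $\mathbf{e}_k\otimes\mathbf{e}_k$ form a basis of the symmetric matrices, and their sum is $2\Id$.
For each $k$ we use the coordinates
\begin{align*}
    t_k:=t-k-h,\qquad s:=x\cdot\mathbf{e}_k,\qquad y:=x-s\mathbf{e}_k.
\end{align*}
We define
\begin{align*}
    \Sigma&:=\bigcup_k\{t_k=0,\ y=0,\ |s|\leq1\},\qquad\dd:=\rho+\dist(\cdot,\Sigma),\\
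    \mathcal{T}_\tau&:=\bigcup_k\{\tau\leq t_k<4\tau,\ |y|\leq2R\sqrt\tau,\ |s|\leq1\}.
\end{align*}
Finally, let $[b]$ be the sum of the suprema over $\mathcal{Q}$ of $|\partial_t^j\nabla^\alpha b|$ with $2j+|\alpha|\leq2$.

\begin{prop}\label{prop:block}
There is an absolute constant $c_0>0$ with the following property.
Let $\gamma_*>0$ and $\gamma\in[\gamma_*,1/100]$, and let $\eta$ be small in terms of $\gamma_*$.
Then there is $\mathsf{c}\in[M^{-1},M]$ such that the following holds.
For every smooth $b$ with $[b]\leq\kappa^{1/2}$ and every traceless symmetric $A$ with $|A|\leq c_0$, there are smooth $U,P,S,f$ which are compactly supported in the interior of $\mathcal{Q}$, depend continuously on $(b,A)$, and satisfy
\begin{align}\label{eq:block}
    \partial_tU-\Delta U+\div(U\otimes U+b\odot U)+\nabla P=f+\div S.
\end{align}
Moreover:
\begin{itemize}
\item[\rm(a)] $|\partial_t^j\nabla^\alpha U|\leq M\dd^{-1-2j-|\alpha|}$ for $2j+|\alpha|\leq2$, and $|U|\leq\kappa^{1/2}\dd^{-1}$ outside $\bigcup_\tau\mathcal{T}_\tau$.
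\item[\rm(b)] $|f|\leq M\eta\dd^{-3}$ and $|\div U|\leq M\eta\dd^{-2}$.
\item[\rm(c)] $S$ is symmetric and supported in $\mathcal{T}_{\rho^2}$, and $|S|\leq M\rho^{-2}$.
\item[\rm(d)] $\int|U|^2d\xx\sim\mathsf{c}\eta$, and
$\bigl|\int(U\otimes U+b\odot U-S)^\circ d\xx-\mathsf{c}\eta A\bigr|\leq\kappa^{1/4}\eta$.
\end{itemize}
\end{prop}

\begin{proof}
We fix the decay order $k_*:=\lceil20/\gamma_*\rceil+10$, and apply Theorem \ref{thm:planar} with $N:=\lceil\eta^{-1/a}\rceil$.
The exponents $C$ below depend on $k_*$ but not on $a$. So we may fix $a$ so large that $N^C\leq M$.
For small $\eta$ we have $\rho^2\geq2e^{-N/100}$.
The field $U$ is a sum of six tubes, and the $k$-th tube is supported in $0<t_k<1$.
We construct one of them and write $t$ for $t_k$.

\smallskip
\noindent{\it Step 1. A slender tube.}
Let $W$ vanish at $t=e^{-N/100}$ and solve
\begin{align*}
    \partial_tW+v\cdot\nabla W-\Delta W=(2+2t\partial_t+y\cdot\nabla)p.
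\end{align*}
Lemma \ref{lemm:drift} and parabolic smoothing give $W=O_*(\jap{t}^{-1})$ for $t\geq\rho^2$.
For $\lambda\in[1,2]$, put $L(s):=\lambda\sqrt\eta\,e^{-Ns^2}$, and define
\begin{align*}
    (\Theta_L,v_L,p_L,\mathfrak{f}_L,w)(t,y,s)
    :=\Bigl(\Theta,\frac vL,\frac p{L^2},\frac{\mathfrak{f}}{L^3},\frac{L'}{L}W\Bigr)\Bigl(\frac t{L^2},\frac yL\Bigr).
\end{align*}
For $\rho^2\leq t\leq1$ and $|s|\leq1$ we have
\begin{align}\label{est:tube}
    |\Theta_L|+\sqrt t\,|v_L|+t|p_L|+|w|\leq N^C\min\{1,L^2/t\}\jap{y/\sqrt t}^{-k_*}.
\end{align}
The same bound holds after applying up to six of the derivatives $t\partial_t$, $\sqrt t\,\nabla_y$ and $\partial_s$.

Put $V:=v_L+w\mathbf{e}_k$ and $\mathcal{F}(U,P):=\partial_tU-\Delta U+\div(U\otimes U)+\nabla P$.
The equation for $W$ says that $(\partial_t+v_L\cdot\nabla_y-\Delta_y)w=-\partial_sp_L$.
Therefore
\begin{align*}
    \mathcal{F}(V,p_L)=\mathfrak{f}_L+\partial_s(wV)-\partial_s^2V,\qquad\div V=\partial_sw.
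\end{align*}
Since $N^{-a}\leq\eta$, these quantities are bounded by $N^C\eta\dd^{-3}$ and $N^C\eta\dd^{-2}$, respectively.

\smallskip
\noindent{\it Step 2. Cutoffs.}
Let $\zeta(t,x)$ equal one on $\{t\leq1/2,\ |x|\leq1/2\}$ and be supported in $\{t<1,\ |x|<1\}$.
Let $\chi(t)$ rise from zero at $t=\rho^2$ to one at $t=2\rho^2$.
We put $(U_0,P_0):=\chi\zeta(V,p_L)$.

The errors caused by $\zeta$ are at most $N^CL^2(\sqrt t+|y|)^{-5}$.
They are supported where $\sqrt t+|y|\geq1/4$, or where $|s|\geq1/4$, and in the latter case $L^2\leq\eta\rho^2$.
So they are at most $N^C\eta\dd^{-3}$.
The errors caused by $\chi$ are $\chi'\zeta V+(\chi^2-\chi)\div(\zeta^2V\otimes V)$. They equal
\begin{align*}
    \div\bigl(\chi'\zeta\Theta_L+(\chi^2-\chi)\zeta^2V\otimes V\bigr)+O(N^C\rho\,\dd^{-3}).
\end{align*}
Let $S$ be this matrix, cut off smoothly between $|y|=R\rho$ and $|y|=2R\rho$.
This last cutoff costs $N^CR^{3-k_*}\dd^{-3}\leq\eta\dd^{-3}$.
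We obtain (c) and
\begin{gather*}
    \mathcal{F}(U_0,P_0)=f_0+\div S,\\
    |f_0|+\sqrt t\,|\nabla f_0|+t|\nabla\div S|\leq N^C\eta\dd^{-3},\\
    |\div U_0|+\sqrt t\,|\nabla\div U_0|\leq N^C\eta\dd^{-2}.
\end{gather*}

\smallskip
\noindent{\it Step 3. Transport by the background.}
Let $\mathcal{D}:=-t\,b\cdot\nabla$, and put $U:=U_0+\mathcal{D}U_0$ and $P:=P_0+\mathcal{D}P_0$.
The term $b\cdot\nabla U_0$ is cancelled by $\partial_t\mathcal{D}U_0$, and \eqref{eq:block} holds with
\begin{align*}
    f={}&f_0+\mathcal{D}(f_0+\div S)-t\,\partial_tb\cdot\nabla U_0-[\Delta,\mathcal{D}]U_0+[\nabla,\mathcal{D}]P_0\\
    &+[\div,\mathcal{D}](U_0\otimes U_0)+\div(\mathcal{D}U_0\otimes\mathcal{D}U_0)+b\cdot\nabla\mathcal{D}U_0\\
    &+U\cdot\nabla b+U\div b+b\div U.
\end{align*}
By \eqref{est:tube} and Step 2, we have $|\div U|\leq N^C\eta\dd^{-2}$, and every term of $f$ is at most $N^C\eta\dd^{-3}$.
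This proves (b).
On the support of $U$ and outside $\bigcup_\tau\mathcal{T}_\tau$, we have $t\geq\eta/\kappa$ or $|y|\geq R\sqrt t$.
So (a) also follows from \eqref{est:tube}.

\smallskip
\noindent{\it Step 4. The mean stress.}
The $N$-fold symmetry makes $\int v\otimes v\,dy$ a multiple of the identity of the plane.
By scaling and \eqref{est:tube}, one tube satisfies
\begin{align*}
    \int U\otimes U\,d\xx=\mathsf{c}\lambda^2\eta(\Id-\mathbf{e}_k\otimes\mathbf{e}_k)+O(N^C\eta^{3/2}),
\end{align*}
where
\begin{align*}
    \mathsf{c}:=\frac12\int_\R e^{-2Ns^2}ds\int_{e^{-N/100}}^\infty\n{v(t)}_{L^2}^2dt\in[N^{-C},N^C].
\end{align*}
Also $\int|U|\,d\xx\leq N^C\eta$ and $\int|S|\,d\xx\leq N^C\rho^2$.
Write $-A=\sum_ka_k\mathbf{e}_k\otimes\mathbf{e}_k$, so that $\sum_ka_k=0$.
For the $k$-th tube we choose $\lambda^2=2+a_k$, which is possible if $c_0$ is small.
The six main terms add up to $\mathsf{c}\eta(8\Id+A)$, and (d) follows.
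\end{proof}

The force $f$ is not cancelled. It is absorbed by the Stokes operator, with the majorant
\begin{align*}
    \phi:=\begin{cases}
        \dd^{-1-2\gamma}, & \dd<1,\\
        \dd^{-5}+\mathbf{1}_{[0,16)}(t)\,\dd^{-3},\quad & \dd\geq1.
    \end{cases}
\end{align*}

\begin{lemm}\label{lemm:Stokes}
Let $f,\mathcal{G},g$ be supported in $\mathcal{Q}$, with $|f|\leq\dd^{-3}$, $|\mathcal{G}|\leq\dd^{-2-2\gamma}$ and $|g|\leq\dd^{-2}$.
Assume that $\int g\,dx=0$ for each $t$, and that $F:=f+\div\mathcal{G}$ satisfies
\begin{align}\label{moments}
    \int F\,d\xx=0,\qquad\Bigl(\int F\otimes x\,d\xx\Bigr)^\circ=0.
\end{align}
Then
\begin{align*}
    \Bigl|\nabla\Delta^{-1}g+\int_{-\infty}^te^{(t-t')\Delta}\mathbb{P}F(t')\,dt'\Bigr|\leq C\log(1/\rho)\,\phi.
\end{align*}
\end{lemm}
\begin{proof}
The set $\Sigma$ has parabolic codimension four.
Hence for $1\leq\sigma\leq3$, the integral of $\dd^{-\sigma}$ over the ball of radius $r$ centered at $\xx$ is at most $Cr^5\max\{r,\dd(\xx)\}^{-\sigma}$.
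Summing over dyadic $r$ and using \eqref{oseen}, we bound the Duhamel term by $C\dd^{-1-2\gamma}$.
The same argument on a time slice, where the codimension is two, gives $|\nabla\Delta^{-1}g|\leq C\log(1/\rho)\dd^{-1}$.
This settles the case $\dd\leq100$.

Let $\dd>100$.
For $0\leq t<16$, both terms are $O(\dd^{-3})$.
For $t\geq16$, we expand the kernel around the origin of the cell.
The terms of parabolic order zero and one vanish by \eqref{moments} and $\div\mathsf{O}=0$.
The remainder is $O(\dd^{-5})$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:pf}
\noindent{\it Step 1. The tree of cells.}
We call $(\gamma,\eta)$ \emph{allowed} if Proposition \ref{prop:block} applies, $\log(1/\rho)\leq M$, and $\kappa$ is below a small absolute constant.
For $\gamma\geq\gamma_*$, this holds once $\eta$ is small in terms of $\gamma_*$.
Put $\gamma_0:=1/100$ and $\eta_j:=2^{-j}\eta_0$, where $\eta_0$ is small.
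We choose $\gamma_j$ non-increasing and tending to zero so slowly that
\begin{align}\label{slow}
    (\gamma_j,\eta_j)\text{ is allowed},\qquad\kappa_{j+1}\leq\kappa_j,\qquad\gamma_j\geq\gamma_0(1+j)^{-1/3}.
\end{align}
For this it suffices to hold $\gamma$ and $\kappa$ constant in turn, halving $\gamma$ each time.
Automatically $\kappa_{j+1}\geq\kappa_j/2$.

A \emph{cell of size $r$} is a translate of $[0,16r^2)\times[-2r,2r)^3$.
Its \emph{own coordinates} are those in which it becomes $\mathcal{Q}$.
Velocities, stresses and forces are rescaled by the factors $r$, $r^2$ and $r^3$.
The root, of generation zero, is $\mathcal{Q}$ with phase zero.
Let $Q$ be a cell of generation $j$. We work in its own coordinates, with the parameters $(\gamma_j,\eta_j)$.

For each level $\tau$, let $r_\tau$ be the largest power of $2$ with $r_\tau\leq\tau^{1/2+\gamma}$.
We tile each slab $\tau\leq t_k<4\tau$ by a grid of cells of size $r_\tau$.
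The \emph{children} of $Q$ are those which meet $\mathcal{T}_\tau$.
They are disjoint and lie in $Q$.
At level $\tau$ there are $O(\tau/r_\tau^2)$ time steps, and each step contains $n_\tau$ children, where
\begin{align*}
    c\tau^{-1/2}\leq n_\tau\leq CR^2\tau r_\tau^{-3}.
\end{align*}
Put $H_\tau:=\lceil\tau^{-6\gamma}\rceil\leq n_\tau$.
In each time step we give the children the phases $i/H_\tau$, $0\leq i<H_\tau$, using each phase at most $2n_\tau/H_\tau$ times.
We let $Q^\circ$ be $Q$ minus its children, and $r_Q$ the size of $Q$ in the original coordinates. We set
\begin{align*}
    \cS:=\bigcap_j\ \bigcup_{\operatorname{gen}Q=j}\overline Q.
\end{align*}
Children have relative size between $\rho_j^2$ and $\eta_j^{1/3}$.
Hence $\log(1/r_Q)\geq cj^2$, while \eqref{slow} gives $\log(1/\rho_j)\leq C(1+j)^{4/3}$.
Therefore
\begin{align}\label{subpoly}
    \rho_j^{-1}\leq C_\varepsilon r_Q^{-\varepsilon}\qquad(\operatorname{gen}Q=j,\ \varepsilon>0).
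\end{align}
Here and below, constants in \eqref{subpoly} and its consequences may depend on $\eta_0$.

\smallskip
\noindent{\it Step 2. The size of the tree.}
Summing over the children of one cell, with relative sizes $r$, we find
\begin{align}\label{sums}
    \sum r^{1+20\gamma}\leq CR^2\sum_\tau\tau^{6\gamma}\leq1,\qquad\sum r^{3/2}\leq\eta^{1/5}.
\end{align}
Children with the same time interval and the same phase have descendants with the same time intervals.
There are $O(\tau^{-8\gamma})$ such classes at level $\tau$.
So the sum of $r^{20\gamma}$ over the classes is at most $C\sum_\tau\tau^{2\gamma}\leq1$.

Given $\delta\in(0,1)$, we cover $\cS$ by the closures of the maximal cells with $r_Q\leq\delta$.
By \eqref{subpoly}, their sizes are $\delta^{1+o(1)}$ as $\delta\to0$.
Since $\gamma_j\to0$, the two sums above show that
\begin{align}\label{cover}
    \text{there are at most $\delta^{-1-o(1)}$ such cells, in at most $\delta^{-o(1)}$ time intervals.}
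\end{align}

Let $E_j(t)$ be the sum of $r_Q$ over the cells of generation $j$ whose time interval contains $t$. We claim that
\begin{align}\label{slice}
    \sup_tE_j(t)\leq C(\eta_0)\prod_{i<j}\kappa_i^{1/4}.
\end{align}
Fix $j\geq1$.
For a cell of generation $i<j$, consider the same sum over its descendants of generation $j$, in its own coordinates.
It vanishes unless some $t_k$ lies in a level interval $[\tau,4\tau)$.
Let $\epsilon_i(\tau)$ be its supremum over such $t$ and all such cells.
Then $\epsilon_{j-1}(\tau)\leq n_\tau r_\tau\leq CR^2\tau^{-2\gamma}$.
At a given time, the proportion of level-$\tau$ children that are at their own level $\tau'$ is at most $C(\tau'+H_\tau^{-1})$. Hence
\begin{align*}
    \epsilon_i(\tau)\leq CR^2\tau^{-2\gamma}\sum_{\tau'}(\tau'+\tau^{6\gamma})\,\epsilon_{i+1}(\tau')\qquad(i<j-1),
\end{align*}
where $R$ and $\gamma$ belong to generation $i$.
The definitions of $\rho$ and $\tau_*$ give
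\begin{align*}
    \sum_\tau(\tau+\eta\kappa^2)R^2\tau^{-2\gamma}&\leq C\gamma^{-1}\kappa^{4/5}\leq\kappa^{1/2},\\
    \sum_\tau(\tau+\eta\kappa^2)R^2\tau^{4\gamma}&\leq C\gamma^{-1}\eta\kappa^{11/4}\leq\kappa^{1/2}\eta\kappa^2.
\end{align*}
So $\mathcal{N}_i:=\sum_\tau(\tau+\eta_i\kappa_i^2)\epsilon_i(\tau)$ satisfies $\mathcal{N}_{j-1}\leq\kappa_{j-1}^{1/4}$ and $\mathcal{N}_i\leq\kappa_i^{1/4}\mathcal{N}_{i+1}$.
This proves \eqref{slice}.

\smallskip
\noindent{\it Step 3. A majorant for the remainder.}
Put $\beta_j:=M_j^3\eta_j$, so that $\beta_j/2\leq\beta_{j+1}\leq\beta_j$.
For a cell $Q$ of generation $j$, let $\phi_Q$ be the function which equals $\beta_j\phi$ in the own coordinates of $Q$, rescaled as a velocity.
Let $\Psi_Q$ be the sum of these functions over $Q$ and all its descendants, and let $\Phi:=\Psi_{\rm root}$.
By \eqref{sums}, $\n{\Phi}_{L^2(\R^4)}\leq C\beta_0$.
We claim that, in the own coordinates of $Q$,
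\begin{align}\label{major}
    \Psi_Q\leq2\beta\phi\quad\text{outside }Q,\qquad
    \Phi\leq\kappa^{-1/6}\eta\,\dd^{-1-2\gamma}\quad\text{on }Q^\circ.
\end{align}

A child $Q'$ of size $r$ with corner $\xx'$ satisfies, at points $\xx\notin Q'$,
\begin{align*}
    \phi_{Q'}(\xx)\leq C\beta\left(\frac{r^4}{(r+|\xx-\xx'|)^5}+\frac{r^2\mathbf{1}_{\{0\leq t-t'<16r^2\}}}{(r+|x-x'|)^3}\right).
\end{align*}
We sum over the children of level $\tau$ not containing $\xx$, and compare the sum with an integral over a neighborhood of $\mathcal{T}_\tau$.
The result is at most
\begin{align*}
    \frac{C\beta\log(1/\rho)}{r_\tau}\min\Bigl\{1,\frac{R^2\tau}{\dd^2}\Bigr\}\quad(\dd\leq20),
    \qquad
    \frac{C\beta R^2\tau}{r_\tau}\phi\quad(\dd\geq1).
\end{align*}
Outside $Q$ we have $\dd\geq1$, and the second bound sums over the levels to at most $\beta\phi/2$.
Induction on the depth of a finite subtree gives the first claim in \eqref{major}.

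Inside $Q$, we sum the first bound over the levels and use the first claim for the children. This gives
\begin{align*}
    \phi_Q(\xx)+\sum_{Q'\not\ni\xx}\Psi_{Q'}(\xx)\leq CMR^{1+2\gamma}\beta\,\dd^{-1-2\gamma}\leq\kappa^{-1/7}\eta\,\dd^{-1-2\gamma}.
\end{align*}
Let $\mathsf{m}_Q$ be the supremum of $\Phi-\Psi_Q$ over $Q$, in its own coordinates.
On a child $Q'$ of level $\tau$, we have $\dd^{-1-2\gamma}\leq1/r_\tau$.
Hence $\mathsf{m}_{Q'}\leq r_\tau\mathsf{m}_Q+\kappa^{-1/7}\eta$.
By induction, $\mathsf{m}_Q\leq C\kappa^{-1/7}\eta$, and the second claim follows.

\smallskip
\noindent{\it Step 4. The fixed point.}
We choose a short interval inside $(0,T)$ and rescale it to $[0,16]$.
If it is short enough, then $\bar u$ and its derivatives of parabolic order at most two are so small on $[0,16]\times\R^3$ that $|\bar u|\leq\kappa_0^{1/2}$ and $[\bar u]\leq\kappa_0^{1/2}$.
Let $\mathscr{X}$ be the set of pairs $(e,(A_Q)_Q)$ such that
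\begin{align*}
    e\in L^2((0,16)\times\R^3),\qquad|e|\leq2\Phi,\qquad|A_Q|\leq c_0,
\end{align*}
where the $A_Q$ are traceless and symmetric.
It is closed and convex in the product topology.

Given an element of $\mathscr{X}$, we define $U_Q,P_Q,S_Q,f_Q$ one generation after another.
We apply Proposition \ref{prop:block} in the own coordinates of $Q$, with the matrix $A_Q$ and the background
\begin{align*}
    b_Q:=\bar u+\sum_{Q'\supsetneq Q}U_{Q'}.
\end{align*}
This is legitimate.
Indeed, by (a), a child $Q'$ of level $\tau$ satisfies, in its own coordinates,
\begin{align*}
    [b_{Q'}]\leq r_\tau[b_Q]+CMr_\tau/\sqrt\tau\leq r_\tau\kappa^{1/2}+CM\tau_*^\gamma\leq(\kappa/2)^{1/2}.
\end{align*}
Let $\hat Q$ be the parent of $Q$. We define the stress
\begin{align*}
    \mathcal{G}_Q:=\mathbf{1}_QS_{\hat Q}+\mathbf{1}_{Q^\circ}\bigl((b_Q+U_Q)\odot e+e\otimes e\bigr),
\end{align*}
where the first term is absent for the root.

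We estimate it in the own coordinates of $Q$.
The first term is non-zero only if $Q$ has the lowest level.
By (c), it is then at most $M\rho^{4\gamma}\leq M\kappa\eta$, with the parameters of $\hat Q$.
On $Q^\circ$, we have $|b_Q|+|U_Q|\leq C\kappa^{1/2}\dd^{-1}$ by (a).
By \eqref{major}, we also have $|e|\leq2\kappa^{-1/6}\eta\rho^{-2\gamma}\dd^{-1}\leq\kappa^{1/2}\dd^{-1}$ there.
Using \eqref{major} once more, we obtain
\begin{align}\label{est:G}
    |\mathcal{G}_Q|\leq C\kappa^{1/3}\eta\,\dd^{-2-2\gamma}.
\end{align}
Still in these coordinates, we put
\begin{align*}
    B_Q&:=\int(U_Q\otimes U_Q+b_Q\odot U_Q-S_Q+\mathcal{G}_Q)^\circ\,d\xx,\\
    F_Q&:=f_Q+\div\bigl(\mathcal{G}_Q-|\mathcal{Q}|^{-1}B_Q\mathbf{1}_Q\bigr),\\
    \mathcal{E}_Q&:=\nabla\Delta^{-1}\div U_Q+\int_{-\infty}^te^{(t-t')\Delta}\mathbb{P}F_Q\,dt',\\
    A_Q'&:=A_Q-B_Q/(\mathsf{c}\eta).
\end{align*}
By (d) and \eqref{est:G}, we have $|A_Q'|\leq CM\kappa^{1/4}\leq c_0$ and $|B_Q|\leq CM\eta$.
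Testing \eqref{eq:block} with affine functions shows that $F_Q$ satisfies \eqref{moments}.
So (b) and Lemma \ref{lemm:Stokes} give $|\mathcal{E}_Q|\leq CM^2\eta\phi$.
In the original coordinates, this implies $|\mathcal{E}_Q|\leq\phi_Q$.

Outside the root and for $0<t<16$, let $\mathcal{G}_\infty:=\bar u\odot e+e\otimes e$. Elsewhere let $\mathcal{G}_\infty:=0$.
By \eqref{major}, $|\mathcal{G}_\infty|\leq C\kappa_0^{1/2}\beta_0\jap{x}^{-3}$.
Hence, by \eqref{oseen},
\begin{align*}
    \mathcal{E}_\infty:=\int_0^te^{(t-t')\Delta}\mathbb{P}\div\mathcal{G}_\infty\,dt'
\end{align*}
satisfies $|\mathcal{E}_\infty|\leq C\kappa_0^{1/2}\beta_0\jap{x}^{-3}\leq\Phi$ for $0<t<16$.
With $e':=-\mathcal{E}_\infty-\sum_Q\mathcal{E}_Q$, the map $(e,(A_Q))\mapsto(e',(A_Q'))$ sends $\mathscr{X}$ into itself.

Each $B_Q$ and $\mathcal{E}_Q$ depends continuously on $e$ and on finitely many of the matrices.
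For fixed $Q$ the sources are uniformly bounded.
So $\mathcal{E}_Q$ ranges over an equicontinuous family dominated by $\phi_Q$, which is precompact in $L^2$.
The same holds for $\mathcal{E}_\infty$, and the series converges in $L^2$ uniformly on $\mathscr{X}$.
Thus the map is continuous with precompact range, and the Schauder--Tychonoff theorem gives a fixed point.
At the fixed point, $B_Q=0$ for every $Q$.

\smallskip
\noindent{\it Step 5. Verification of the equation.}
We define
\begin{align*}
    u:=\bar u+U+e,\qquad U:=\sum_QU_Q.
\end{align*}
By (d) and \eqref{sums}, the series converges absolutely in $L^2$.
The series $\sum_Qf_Q$, $\sum_QS_Q$ and $\sum_Q\mathcal{G}_Q$ converge absolutely in $L^1$.
The definition of $e$ gives $\div e=-\div U$ and $e(0)=0$.

Two blocks overlap only if one cell contains the other.
So summing \eqref{eq:block} over $Q$ gives, modulo gradients,
\begin{align*}
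    \partial_tU-\Delta U+\div(U\otimes U+\bar u\odot U)=\sum_Q(f_Q+\div S_Q).
\end{align*}
The sets $Q^\circ$ partition the root up to a null set, and $\bar u+U=b_Q+U_Q$ on $Q^\circ$.
Also, the children of $Q$ cover the support of $S_Q$. Therefore, modulo gradients,
\begin{align*}
    \partial_te-\Delta e
    &=-\sum_Q(f_Q+\div\mathcal{G}_Q)-\div\mathcal{G}_\infty\\
    &=-\sum_Q(f_Q+\div S_Q)-\div\bigl((\bar u+U)\odot e+e\otimes e\bigr).
\end{align*}
Adding these two equations to that of $\bar u$, we see that $u$ solves \eqref{eq:NS} for $0<t<16$. We put $u:=\bar u$ at earlier times.

It differs from $\bar u$.
Indeed, $\n{U_{\rm root}}_{L^2}\geq c(\eta_0/M_0)^{1/2}$, while the other blocks and $e$ have total $L^2$ norm at most $C(M_0\eta_0)^{1/2}\eta_0^{1/5}+C\beta_0$.

\smallskip
\noindent{\it Step 6. Regularity.}
The series defining $u$ converge locally uniformly outside $\cS$, so $u$ is continuous there.
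By (a) and \eqref{major},
\begin{align}\label{point}
\begin{aligned}
    |u|&\leq\rho_j^{-2}r_Q^{-1}&&\text{on }Q^\circ,\ \operatorname{gen}Q=j,\\
    |u-\bar u|&\leq C\beta_0\jap{x}^{-3}&&\text{outside the root, for }t\leq16.
\end{aligned}
\end{align}
Every cell meets $\cS$. So \eqref{subpoly} and \eqref{point} give \eqref{typeI}, and \eqref{serrin} gives smoothness in $x$.

By \eqref{slice} and \eqref{slow}, the integral of $|u(t)|^2$ over the time slices of the sets $Q^\circ$ of generation $j$ is at most
\begin{align*}
    C\rho_j^{-4}E_j(t)\leq C\exp\bigl(C(1+j)^{4/3}-cj^{5/3}\bigr).
\end{align*}
This is summable uniformly in $t$.
Each time slice of $\cS$ is a null set, so Vitali's theorem gives $u\in C([0,16];L^2)$.

Put $\delta(\xx):=\min\{1,\dist(\xx,\cS)\}$.
From \eqref{typeI} and \eqref{serrin} we get $|\nabla u|\leq C_\varepsilon\delta^{-2-\varepsilon}$.
Hence, for $0<s<1$ and $x'\in\R^3$,
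\begin{align*}
    |u(t,x)-u(t,x')|\leq C_\varepsilon|x-x'|^s\bigl(\delta(t,x)^{-1-s-\varepsilon}+\delta(t,x')^{-1-s-\varepsilon}\bigr).
\end{align*}
By \eqref{cover}, for small $r$ the set $\{\delta<r\}$ lies over a set of times of measure $r^{2-o(1)}$, and each of its time slices has measure at most $r^{2-o(1)}$.
So its indicator has $L^p_tL^q_x$ norm at most $r^{2/p+2/q-o(1)}$.
Summing over dyadic $r$, we obtain (iii) on bounded sets.
For large $|x|$, interpolation between \eqref{point} and \eqref{serrin} gives $|\nabla^k(u-\bar u)|\leq C_k\jap{x}^{-2}$ for all $k$.
This proves (iii) on $[0,16]$.

The same bounds show that $u(16)\in H^m$ for all $m$.
Moreover, $\n{u(16)-\bar u(16)}_{L^3}\leq C\beta_0$.
The $L^3$ norm is scaling invariant, and classical solutions are stable under small $L^3$ perturbations; see for example \cite{GIP}.
So if $\eta_0$ is small in terms of $\bar u$, then $u$ continues as a classical solution up to the final time.

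Undoing the scaling, we obtain a solution on $[0,T]$.
By \eqref{cover}, it satisfies (ii), and $\cS$ has dimension at most one.
The lower box dimension of $\cS$ is at least one.
Otherwise \eqref{cover} could be improved by a power along a sequence of scales.
But the children of a cell cover segments of length two in its own coordinates, so their relative sizes have sum at least one.
The maximal cells in \eqref{cover} therefore have sizes with sum at least one; they are disjoint, have size $\delta^{1+o(1)}$, and all meet $\cS$.
So at least $\delta^{-1+o(1)}$ balls of radius $\delta$ are needed at every small scale $\delta$.

Finally, solutions built on pairwise disjoint time intervals depart from $\bar u$ at different times.
Hence there are infinitely many of them, and the proof is complete.
\qed

\begin{thebibliography}{99}
\bibitem{Aref} H. Aref, \emph{Motion of three vortices}, Phys. Fluids \textbf{22} (1979), 393--400.
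\bibitem{BCK} E. Bru\`e, M. Colombo, and A. Kumar, \emph{Flexibility of two-dimensional Euler flows with integrable vorticity}, arXiv:2408.07934.
\bibitem{BCV} T. Buckmaster, M. Colombo, and V. Vicol, \emph{Wild solutions of the Navier--Stokes equations whose singular sets in time have Hausdorff dimension strictly less than $1$}, J. Eur. Math. Soc. \textbf{24} (2022), 3333--3378.
\bibitem{BV} T. Buckmaster and V. Vicol, \emph{Nonuniqueness of weak solutions to the Navier--Stokes equation}, Ann. of Math. (2) \textbf{189} (2019), 101--144.
\bibitem{CKN} L. Caffarelli, R. Kohn, and L. Nirenberg, \emph{Partial regularity of suitable weak solutions of the Navier--Stokes equations}, Comm. Pure Appl. Math. \textbf{35} (1982), 771--831.
\bibitem{CarlenLoss} E. A. Carlen and M. Loss, \emph{Optimal smoothing and decay estimates for viscously damped conservation laws, with applications to the $2$-D Navier--Stokes equation}, Duke Math. J. \textbf{81} (1995), 135--157.
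\bibitem{CSTY} C.-C. Chen, R. M. Strain, T.-P. Tsai, and H.-T. Yau, \emph{Lower bounds on the blow-up rate of the axisymmetric Navier--Stokes equations II}, Comm. Partial Differential Equations \textbf{34} (2009), 203--232.
\bibitem{CCFS} A. Cheskidov, P. Constantin, S. Friedlander, and R. Shvydkoy, \emph{Energy conservation and Onsager's conjecture for the Euler equations}, Nonlinearity \textbf{21} (2008), 1233--1252.
\bibitem{CDP} A. Cheskidov, M. Dai, and S. Palasek, \emph{Instantaneous Type I blow-up and non-uniqueness of Navier--Stokes flows}, arXiv:2511.09556.
\bibitem{CH} A. Cheskidov and H. Hou, \emph{On non-uniqueness of mild solutions and stationary singular solutions to the Navier--Stokes equations}, arXiv:2603.03666.
\bibitem{CL20} A. Cheskidov and X. Luo, \emph{Energy equality for the Navier--Stokes equations in weak-in-time Onsager spaces}, Nonlinearity \textbf{33} (2020), 1388--1403.
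\bibitem{CL22} A. Cheskidov and X. Luo, \emph{Sharp nonuniqueness for the Navier--Stokes equations}, Invent. Math. \textbf{229} (2022), 987--1054.
\bibitem{CP} M. P. Coiculescu and S. Palasek, \emph{Non-uniqueness of smooth solutions of the Navier--Stokes equations from critical data}, Invent. Math. (2025).
\bibitem{DS} S. Daneri and L. Sz\'ekelyhidi, Jr., \emph{Non-uniqueness and h-principle for H\"older-continuous weak solutions of the Euler equations}, Arch. Ration. Mech. Anal. \textbf{224} (2017), 471--514.
\bibitem{DD} M. Dolce and M. Donati, \emph{Viscous vortex crystals}, arXiv:2602.23134.
\bibitem{DG} M. Dolce and Th. Gallay, \emph{The long way of a viscous vortex dipole}, arXiv:2407.13562.
\bibitem{FJR} E. B. Fabes, B. F. Jones, and N. M. Rivi\`ere, \emph{The initial value problem for the Navier--Stokes equations with data in $L^p$}, Arch. Rational Mech. Anal. \textbf{45} (1972), 222--240.
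\bibitem{Fujii} M. Fujii, \emph{Sharp non-uniqueness for the Navier--Stokes equations in scaling critical spaces}, arXiv:2602.19846.
\bibitem{Galdi} G. P. Galdi, \emph{On the energy equality for distributional solutions to Navier--Stokes equations}, Proc. Amer. Math. Soc. \textbf{147} (2019), 785--792.
\bibitem{GIP} I. Gallagher, D. Iftimie, and F. Planchon, \emph{Asymptotics and stability for global solutions to the Navier--Stokes equations}, Ann. Inst. Fourier \textbf{53} (2003), 1387--1424.
\bibitem{Gallay} Th. Gallay, \emph{Interaction of vortices in weakly viscous planar flows}, Arch. Ration. Mech. Anal. \textbf{200} (2011), 445--490.
\bibitem{GW02} Th. Gallay and C. E. Wayne, \emph{Invariant manifolds and the long-time asymptotics of the Navier--Stokes and vorticity equations on $\R^2$}, Arch. Ration. Mech. Anal. \textbf{163} (2002), 209--258.
\bibitem{GW05} Th. Gallay and C. E. Wayne, \emph{Global stability of vortex solutions of the two-dimensional Navier--Stokes equation}, Comm. Math. Phys. \textbf{255} (2005), 97--129.
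\bibitem{HQSZ} T. Y. Hou, X. Qin, P. Song, and W. Zhang, \emph{A viscous cascade construction of nonunique Leray--Hopf solutions to the unforced 3D Navier--Stokes equations}, arXiv:2611.06117.
\bibitem{HWY} T. Y. Hou, Y. Wang, and C. Yang, \emph{Nonuniqueness of Leray--Hopf solutions to the unforced incompressible 3D Navier--Stokes equation}, arXiv:2509.25116.
\bibitem{Leray} J. Leray, \emph{Sur le mouvement d'un liquide visqueux emplissant l'espace}, Acta Math. \textbf{63} (1934), 193--248.
\bibitem{Lions} J.-L. Lions, \emph{Sur la r\'egularit\'e et l'unicit\'e des solutions turbulentes des \'equations de Navier Stokes}, Rend. Sem. Mat. Univ. Padova \textbf{30} (1960), 16--23.
\bibitem{NW} Q.-H. Nguyen and Z. Wang, \emph{Flexibility for the three-dimensional Navier--Stokes equations via moving Hill vortices}, arXiv:2608.20068.
\bibitem{OGY} E. Ott, C. Grebogi, and J. A. Yorke, \emph{Controlling chaos}, Phys. Rev. Lett. \textbf{64} (1990), 1196--1199.
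\bibitem{Scheffer} V. Scheffer, \emph{Nearly one dimensional singularities of solutions to the Navier--Stokes inequality}, Comm. Math. Phys. \textbf{110} (1987), 525--551.
\bibitem{Serrin} J. Serrin, \emph{On the interior regularity of weak solutions of the Navier--Stokes equations}, Arch. Rational Mech. Anal. \textbf{9} (1962), 187--195.
\bibitem{Shinbrot} M. Shinbrot, \emph{The energy equation for the Navier--Stokes system}, SIAM J. Math. Anal. \textbf{5} (1974), 948--954.
\bibitem{Xia} Z. Xia, \emph{The existence of noncollision singularities in Newtonian systems}, Ann. of Math. (2) \textbf{135} (1992), 411--468.
\bibitem{Zhao} X. Zhao, \emph{Compactly supported finite-energy stationary solutions of the three-dimensional Navier--Stokes equations}, arXiv:2608.17383.
\end{thebibliography}
\end{document}
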